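\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[comma]{natbib}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\diff}{\,\mathrm{d}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sfs}{\mathsf{s}}
\newcommand{\sfz}{\mathsf{z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Infinite monochromatic sums and products:\\ a finitely additive approach}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every finite coloring of the positive integers has a monochromatic pair $\{x+y,xy\}$, but some colorings admit no infinite set whose pairwise sums and products share a color. Kra, Moreira, Richter, and Robertson asked what happens with two infinite sets. We answer their question: some color class always contains both $B+C$ and $BC$, with $B$ and $C$ infinite. We let two players choose integers according to a translation-invariant mean, and we couple the two orders in which their payoff can be integrated. Moving prime factors from one player to the other leaves the product unchanged. This separates sums from products and reduces the problem to Ramsey's theorem.
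\end{abstract}

\section{Introduction}

\citet{H74} proved that every finite coloring of $\N=\{1,2,\dots\}$ admits an infinite set whose finite sums have one color. The same is true of finite products. The two statements cannot be merged, even for sums and products of pairs \citep{H84,HIL}.

For finite patterns the situation is better. \citet{GS} found monochromatic sets $\{x,y,x+y,xy\}$ in prime fields, and \citet{Mor} found $\{x,x+y,xy\}$ in $\N$. \citet{BS} and \citet{Alw} treated the rationals, and \citet{Ric} gave an analytic proof for $\{x+y,xy\}$ in $\N$. A recent preprint \citep{OAI} proves Hindman's conjecture on the sums and products of arbitrarily large finite subsets of $\N$.

Infinite patterns involving one operation occur in every dense set. \citet{MRR} showed that a set of positive density contains $B+C$ with $B$ and $C$ infinite, and \citet{KMRR24} allowed any number of summands.

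\citet[Question~5.3]{KMRR25} asked whether, in every finite partition of $\N$, one cell contains both $B+C$ and $BC$ for some infinite $B$ and $C$. \citet{Gri} obtained infinite additive and multiplicative configurations in parallel, possibly of different colors. \citet{LS} answered two neighboring questions of the same survey in the negative. To our knowledge Question~5.3 has remained open.

Here we show that the answer is positive. Our starting point is the work of \citet{CS} on games played on a countable group. They use invariant means as mixed strategies and account for every order of integration. They exploit payoffs that depend only on the group operation by passing a group element from one player's variable to another's. We follow this plan with two changes. We couple the two orders of integration instead of averaging them, which yields a criterion for finding $B$ and $C$. Also, no mean on $\N$ is invariant for both operations, so we use one that is translation invariant and scales under dilations.

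Section~\ref{se:model} sets up the model and states the theorem. Sections~\ref{se:add} and~\ref{se:mult} analyze the additive and multiplicative parts of the payoff. The theorem is proved in Section~\ref{se:proof}. Section~\ref{se:ex} gives examples and Section~\ref{se:concl} concludes.

\section{Sum-product games}\label{se:model}

\subsection{The mean}

For $s>1$ let $\zeta_s(n)=n^{-s}/\zeta(s)$. Under $\zeta_s$ the valuations $v_p$ are independent and geometric with ratio $p^{-s}$. Choose $s_j\downarrow1$ so fast that $\zeta_{s_j}(J_j)\to1$ for some disjoint intervals $J_j$. Limits in $s$ are taken along a fixed nonprincipal ultrafilter on this sequence. The mean $m(f)=\lim_s\sum_n\zeta_s(n)f(n)$ satisfies
\begin{equation}\label{eq:mean}
m(f(\cdot+1))=m(f),\qquad m(f(a\,\cdot))=a\,m(f1_{a\N})\quad(a\in\N).
\end{equation}
Let $\mu$ be the corresponding probability measure on $X=\beta\N$.

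Every bounded measurable function on $X$ agrees a.e.\ with a bounded sequence. Indeed, let $f_k$ be uniformly bounded sequences with $m|f_k-f_l|<2^{-k}$ for $k<l$. Let $k(j)\le j$ be the largest index up to which these inequalities hold for $\zeta_{s_j}$. The sequence equal to $f_{k(j)}$ on $J_j$ is then the $L^1$ limit of the $f_k$.

Let $u:X\to\widehat{\mathbb Z}$ be the natural map and let $b=(v_p)_p$. Denote by $\cI$ the $\sigma$-algebra of translation-invariant sets. We call $\cI$-measurable functions \emph{labels}. On labels, $T_a\varphi=\varphi(a\,\cdot)$ preserves integrals and has inverse $\varphi\mapsto\varphi(\lfloor\cdot/a\rfloor)$. Thus the multiplicative group $G=\Q_{>0}$ has a measure-preserving action $T$ on $\cI$.

Write $e(\theta)=e^{2\pi i\theta}$ and fix a $\Q$-linear complement $V$ of $\Q$ in $\mathbb R$. By a \emph{phase} we mean a sequence $e(\theta_1n+\theta_2n^2)$ with $\theta\in V^2$. By Weyl's theorem the phases are orthonormal, and $\cI$, $u$, and the family of phases are independent.

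\subsection{The two orders of integration}

Two players choose $x$ and $y$ according to $m$ and receive a common bounded payoff $F(x,y)$. The Radon--Nikodym theorem gives kernels $W_F,W'_F\in L^\infty(\mu\otimes\mu)$ such that, for all bounded $U,U'$,
\begin{align*}
\int W_F\cdot(U\otimes U')&=m_x\,m_y\,F(x,y)U(x)U'(y),\\
\int W'_F\cdot(U\otimes U')&=m_y\,m_x\,F(x,y)U(x)U'(y).
\end{align*}
For Wald's payoff $F=1_{x<y}$ we get $W_F=1$ and $W_F'=0$. The next proposition, a variant of an argument of \citet{DN} and \citet{MRR}, applies when the kernels overlap.

\begin{proposition}\label{pr:box}
If $F=1_R$ and $\int W_FW'_F>0$, then $R\supset B\times C$ for some infinite $B,C\subset\N$.
\end{proposition}

\begin{proof}
Suppose that $P,Q\subset\N$ satisfy $\int_{P\times Q}W_FW'_F>0$. Put $v(y)=1_Q(y)\int_PW_FW'_F\diff\mu(x)$, and let $R_x$ be the section of $R$ at $x$. Then
\[
m_x\Big(1_P(x)\int_{R_x}v\diff\mu\Big)=\int W_F\cdot(1_P\otimes v)\ge\int v^2\diff\mu>0.
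\]
So for infinitely many $x\in P$ the pair $(P,Q\cap R_x)$ has the same property as $(P,Q)$. Add a new such $x$ to $B$ and replace $Q$ by $Q\cap R_x$. Starting from $P=Q=\N$, alternate this step with the symmetric one.
\end{proof}

The formula $\int F\otimes F'\diff\sigma=\int W_FW'_{F'}$ defines a probability measure $\sigma$ on $\beta(\N^2)\times\beta(\N^2)$, which couples the two orders. A function of $x$ alone, or of $y$ alone, takes a.s.\ the same value on both factors. Let translations and dilations of $(x,y)$ act on both factors at once. By \eqref{eq:mean}, $\sigma$ is translation invariant and
\begin{equation}\label{eq:scale}
\int\Phi(ax,cy)\diff\sigma=ac\int\Phi\,1_{a\mid x}1_{c\mid y}\diff\sigma.
\end{equation}

Our main result is the following.

\begin{theorem}\label{th:main}
For every partition $\N=E_1\cup\dots\cup E_r$ there are an index $i$ and infinite sets $B,C\subset\N$ such that $(B+C)\cup BC\subset E_i$.
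\end{theorem}

We will find $a,D\in\N$ and $i$ such that Proposition~\ref{pr:box} applies to
\begin{equation}\label{eq:payoff}
F(x,y)=1_{E_i}(D(ax+y))\,1_{E_i}(aD^2xy).
\end{equation}
Dilating the two resulting sets by $aD$ and $D$ then proves the theorem.

\section{Separating sums from products}\label{se:add}

The first lemma is a two-variable form of the orthogonality criterion of \citet{Kat}.

\begin{lemma}\label{le:katai}
Let $\Phi,\Xi\in L^\infty(\sigma)$, with $\Xi(px,y)=\Xi(x,py)$ for all primes $p$. Put $C(p,q)=\int\Phi(px,qy)\overline{\Phi(qx,py)}\diff\sigma$. Suppose that, for each prime $p$, the average of $|C(p,q)|$ over the primes $q\le Q$ tends to $0$ as $Q\to\infty$. Then $\int\Xi\Phi\diff\sigma=0$.
\end{lemma}

\begin{proof}
Assume $|\Phi|,|\Xi|\le1$. Let $S$ be a finite set of primes and $L=\sum_{p\in S}1/p$. The function $L^{-1}\sum_{p\in S}1_{p\mid x}$ is within $L^{-1/2}$ of $1$ in $L^2$. By \eqref{eq:scale}, $\int\Xi\Phi$ is therefore within $L^{-1/2}$ of
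\[
\frac1L\sum_{p\in S}\frac1p\int\Xi(x,py)\Phi(px,y)\diff\sigma=\int\Xi\cdot\frac1L\sum_{p\in S}1_{p\mid y}\Phi(px,y/p)\diff\sigma.
\]
By Cauchy--Schwarz, the squared modulus of this is at most $L^{-1}+L^{-2}\sum_{p\ne q}|C(p,q)|/pq$. Let $S$ consist of the primes in $M$ intervals $(Q_j,Q_j^2]$, with $Q_j$ increasing fast enough. The bound is then $O(1/M)$.
\end{proof}

Call a bounded $\varphi$ a \emph{relative eigenfunction} if $\varphi(\cdot+1)=\kappa\varphi$ for a unimodular label $\kappa$. Write $\Delta_nf=f(\cdot+n)\bar f$. If a bounded $f$ is orthogonal to all relative eigenfunctions, then $\|\E(\Delta_nf\mid\cI)\|_2^2$ has Ces\`aro mean zero \citep[Theorem~5.2]{FH}. This sequence is positive definite, so it is the Fourier transform of a measure without atoms. Vinogradov's theorem says that $e(q\theta)$ averages to zero over the primes for irrational $\theta$ \citep{IK}. Hence, for such $f$ and every $j\in\N$,
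\begin{equation}\label{eq:vino}
\frac1{\pi(Q)}\sum_{q\le Q}\|\E(\Delta_{jq}f\mid\cI)\|_2\to0.
\end{equation}

\begin{lemma}\label{le:quad}
Let $f$ be bounded and orthogonal to $e(\theta n^2)\varphi(n)$ for all real $\theta$ and all relative eigenfunctions $\varphi$. Then both kernels of $f(ax+cy)g(xy)$ vanish, for all $a,c\in\N$ and all bounded sequences $g$.
\end{lemma}

\begin{proof}
By symmetry we consider only $W$, so that $y$ is integrated first. We apply Lemma~\ref{le:katai} to $\Xi=g(xy)$ and $\Phi=U(x)U'(y)f(ax+cy)$. Fix $p$ and $j\ge1$, and put $f_1=\Delta_{apj}f$ and $f_2=\Delta_{aqj}f$. By van der Corput's inequality in $x$, it suffices to show that
\begin{equation}\label{eq:vdc}
m_x\big|m_y\,f_1(apx+cqy)\overline{f_2(aqx+cpy)}\big|
\end{equation}
averages to zero over the primes $q$. We may assume $q>acp$. Split $f_1$, which does not depend on $q$, into its parts with continuous and discrete spectrum under translation.

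Consider the continuous part $f_1^c$, and write the absolute value in \eqref{eq:vdc} as a weight depending on $x$. The translation $(x,y)\mapsto(x+cpk,y-aqk)$ fixes the argument of $f_2$. It shifts that of $f_1^c$ by $Mk$, where $M=ac(p^2-q^2)$. Averaging over $k$ and using Cauchy--Schwarz, we bound the squared contribution by a constant times the average over $k,k'$ of
\[
\sum_{l\bmod cq}\Big|\int\Delta_{M(k-k')}f_1^c(n)\,e(ln/cq)\diff\mu\Big|.
\]
This average tends to zero by Wiener's lemma.

The law of $apx+cqy$ has density at most $ap$ with respect to $\mu$, whatever $q$ is. By $L^2$ approximation we may thus replace the discrete part by $e(\theta n)\varphi(n)$, with $\varphi$ a bounded label. Substitute $n=aqx+cpy$ and expand the congruence condition on $n$ in the characters $e(lqn/cp)$. Then \eqref{eq:vdc} is at most
\[
\|\varphi\|_\infty\sum_{l\bmod cp}\big\|\E\big(\Delta_{aqj}[f(n)e(-\theta_ln^2)]\mid\cI\big)\big\|_2,\qquad
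\theta_l=\frac{\theta/p+l/cp}{2aj}.
\]
The $\theta_l$ do not depend on $q$, so \eqref{eq:vino} applies.
\end{proof}

Let $f:\N\to[0,1]$. Its conditional expectation given $\cI$, $u$, and the phases has the form $\sum_{\theta\in V^2}f_\theta(n,u(n))e(\theta_1n+\theta_2n^2)$, where $f_\theta$ is a label in its first argument. We will use only countably many $f$, so all their frequencies lie in a countable $\Q$-subspace $V_0\subset V$. Put $\omega(n)=(e(\theta n),e(\theta n^2))_{\theta\in V_0}$ and write the conditional expectation as $\tilde f(n,u(n),\omega(n))$. Define
\begin{equation}\label{eq:O}
\begin{split}
O_f(x,y)&=\sum_\theta f_\theta(y,u(y))\overline{f_\theta(x,u(y))}\\
&=\int\tilde f(y,u(y),\omega)\,\tilde f(x,u(y),\omega)\diff\omega\ \in[0,1].
\end{split}
\end{equation}

Let $w_g$ be the kernel $W$ of $g(xy)$; the other kernel is then $w_g(y,x)$. By Bessel's inequality, $w_g$ is the constant $m(g)$ when $g$ is a trigonometric polynomial with frequencies in $V$. Fix Fej\'er kernels $h_j\ge0$, that is, trigonometric polynomials with frequencies in $V_0$ such that $m(h_j)=1$ and $m(h_je(\theta\,\cdot))\to1$ for all $\theta\in V_0$.

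\begin{proposition}\label{pr:add}
Given $f$ and $\varepsilon>0$, there is $M$ with the following property. If $M\mid a$, $j\ge j_0(a)$, $0\le g\le h_j$, and $F(x,y)=f(ax+y)g(xy)$, then
\[
\Big|\int W_FW_F'-\int O_f(ax,y)\,w_g(x,y)\,w_g(y,x)\Big|\le\varepsilon.
\]
\end{proposition}

\begin{proof}
Let $\sfs,\sfz$ and $\sfs',\sfz'$ denote $ax+y$ and $xy$ on the two factors of $\sigma$. The first integral equals $\int f(\sfs)f(\sfs')\,\Xi\diff\sigma$, where $\Xi=g(\sfz)g(\sfz')$. Both $\sfs$ and $\sfs'$ have law $\mu$. Linear exponentials agree on $\sfs$ and $\sfs'$, while a label $\kappa$ satisfies $\kappa(\sfs)=\kappa(y)$ and $\kappa(\sfs')=\kappa(ax)$.

The functions $e(\theta n^2)\varphi(n)$ of Lemma~\ref{le:quad} span a self-adjoint algebra. By that lemma we may project $f$ on its closure. Consider then
\[
\Phi=e(\theta\sfs^2)\varphi(\sfs)\,e(\theta'\sfs'^2)\varphi'(\sfs'),
\]
where $\varphi,\varphi'$ are relative eigenfunctions with eigenvalues $\kappa,\kappa'$. For $p\ne q$, average the integrand of $C(p,q)$ over the translations $(x+pk,y-aqk)$. They fix $\Phi(qx,py)$ and shift both arguments of $\Phi(px,qy)$ by $n=a(p^2-q^2)k$.

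If $\theta+\theta'$ is irrational, Weyl's theorem gives $C(p,q)=0$. Otherwise restrict $k$ to multiples of its denominator. The integrand is then multiplied by $(\kappa(qy)\kappa'(apx))^n$. So $C(p,q)=0$ unless $\kappa(qy)\kappa'(apx)$ is a root of unity on a non-null part of the support of the integrand.

Split $\varphi$ according to the atoms of the law of $\kappa$, and likewise $\varphi'$. Since $x$ and $y$ are independent, Lemma~\ref{le:katai} shows that the nonatomic parts contribute nothing. By averaging over translations, they also contribute nothing to $\tilde f$. Each atomic part is a label times a linear exponential, and only pairs whose frequencies cancel modulo $\Q$ survive. Therefore
\[
\int W_FW'_F=\sum_{\theta\in V_0^2}\int f_\theta(y,u(\sfs))\overline{f_\theta(ax,u(\sfs))}\,e(2a\theta_2\sfz)e(-2a\theta_2\sfz')\,\Xi\diff\sigma.
\]
Since $w_{h_j}=1$, the term indexed by $\theta$ is bounded by $\|f_\theta\|_2^2$, uniformly in $a,j,g$. It thus suffices to treat one term. We have $u(\sfs)=au(x)+u(y)$, so replacing $u(\sfs)$ by $u(y)$ costs arbitrarily little once $a$ is sufficiently divisible. Removing the exponentials costs at most $2\|f_\theta\|_2^2\,m(h_j|e(2a\theta_2\,\cdot)-1|^2)^{1/2}$, which tends to $0$ as $j\to\infty$.
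\end{proof}

\section{The structure of multiplicative payoffs}\label{se:mult}

We identify $\widehat G$ with the unimodular completely multiplicative sequences and call its elements \emph{characters}. Put
\[
\cD=\Big\{\psi\in\widehat G:\sum_p|1-\psi(p)|^2/p<\infty\Big\}.
\]
The $u$-measurable characters span $L^2(u)$, because they include the Dirichlet characters modified at finitely many primes. Let $\cT$ be the $\sigma$-algebra of dilation-invariant sets.

For a finite set $S$ of primes, a $\mu$-random point factors as $ny$, with $n$ and $y$ independent. Here $n$ is composed of primes of $S$ and has law proportional to $1/n$, and $y$ has the law $\mu^S$ of a point conditioned to be coprime to $S$. Put $I_n\varphi=\varphi(n\,\cdot)\in L^2(\mu^S)$. The orthogonal projection on $\{\varphi:\varphi(p\,\cdot)=\psi(p)\varphi\text{ for }p\in S\}$ is
\[
(P_{\psi,S}\varphi)(ny)=\psi(n)\,\E_{n'}\overline{\psi(n')}\varphi(n'y).
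\]

Let $\cS_\psi$ be the $L^2$ closure of the functions that satisfy $\varphi(p\,\cdot)=\psi(p)\varphi$ for all large $p$. Then $\varphi\in\cS_\psi$ if and only if $P_{\psi,S}\varphi\to\varphi$ as $\min S\to\infty$. Conditioning on the valuations at small primes shows that $\cS_\psi=\psi L^2(b,\cT)$. Let $\cS$ be the $\sigma$-algebra generated by $\cT$ and the characters, so that the $\cS_\psi$ span $L^2(\cS)$.

\begin{lemma}\label{le:class}
\begin{enumerate}[{\rm(a)}]
\item If $\vartheta$ is a complex measure on $\cD$, then $n\mapsto\int\psi(n)\diff\vartheta(\psi)$ is $b$-measurable. The spaces $\cS_\psi$ and $\cS_{\psi'}$ coincide if $\psi\overline{\psi'}\in\cD$ and are orthogonal otherwise.
\item $\cT$ is independent of the family of characters, and $\omega$ is independent of $\cS$.
\item On labels, the projection on $\cS_\psi$ is the spectral projection of $T$ for the set $\psi\cD$.
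\end{enumerate}
\end{lemma}

\begin{proof}
If $v$ is geometric with ratio $\varrho$, then
\begin{equation}\label{eq:geom}
|\E\psi(p)^v|^{-2}=1+\varrho|1-\psi(p)|^2/(1-\varrho)^2.
\end{equation}

(a) For $\psi\in\cD$, the variance of $\psi$ under $\zeta_s$ given $(v_p)_{p\le Q}$ tends to $0$ as $Q\to\infty$, uniformly in $s$. Dominated convergence gives the first claim. For $\psi\notin\cD$ and any $Q$, \eqref{eq:geom} shows that $P_{1,S}P_{\psi,S}\to0$ as $S$ exhausts the primes above $Q$. Hence $\cS_\psi\perp\cS_1$, and the second claim follows.

(b) By \eqref{eq:mean}, $\cT$ is independent of $b$. By (a), it is then independent of the characters. Let $\beta\in L^\infty(\cT)$, and apply Lemma~\ref{le:katai} to $\Xi=\psi(xy)\beta(y)$ and to $\overline{\psi(x)}$ times a nontrivial phase in $y$. It shows that $\psi\beta$ is orthogonal to that phase.

(c) If a label $\varphi$ has spectral measure $\vartheta$, then $\|P_{\psi,S}\varphi\|_2^2=\int|\E_n(\chi\bar\psi)(n)|^2\diff\vartheta(\chi)$. By \eqref{eq:geom}, the projection of $\varphi$ on $\cS_\psi$ has squared norm $\vartheta(\psi\cD)$. Apply this to the spectral parts of $\varphi$ on $\psi\cD$ and on its complement.
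\end{proof}

We need the product test of \citet[Theorem~1]{HM}. Let $\varphi$ be a unit vector in a finite tensor product of Hilbert spaces. The \emph{purity} of a set of factors is $\operatorname{tr}\rho^2$, where $\rho$ is the reduced density operator of $\varphi$ on those factors. If the average purity over all sets of factors is at least $1-\varepsilon$, then $\varphi$ is within $O(\sqrt\varepsilon)$ of an elementary tensor. The constant is absolute, so the result extends from finite to infinite dimensions.

\begin{theorem}\label{th:kernel}
For every bounded sequence $g$ there is a Schmidt decomposition $w_g=\sum_j c_j\,\varphi_j\otimes\varphi'_j$ in which $\varphi_j$ and $\varphi_j'$ lie in a common space $\cS_{\psi_j}$.
\end{theorem}

\begin{proof}
Start from any Schmidt decomposition. Let $n,n'$ be independent $S$-parts. Write $\approx$ for equality up to an error that tends to $0$ in probability as $\min S\to\infty$. Both $w_g(nx,n'y)$ and $w_g(n'x,ny)$ are the kernel of $g(nn'xy)$, so
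\[
\sum_jc_j\,I_n\varphi_j\otimes I_{n'}\varphi'_j=\sum_jc_j\,I_{n'}\varphi_j\otimes I_n\varphi'_j.
\]
On either side the tail $j>J$ has expected squared norm $\sum_{j>J}c_j^2$. Moreover $\langle I_n\varphi,I_n\varphi'\rangle\approx\langle\varphi,\varphi'\rangle$ by reverse martingale convergence. So both sides are approximate Schmidt decompositions.

Fix a nonzero singular value and collect its singular vectors in finite columns $\boldsymbol\varphi,\boldsymbol\varphi'$. By continuity of spectral projections there are unitary matrices $U=U_S(n,n')$ with
\begin{equation}\label{eq:U}
I_n\boldsymbol\varphi\approx UI_{n'}\boldsymbol\varphi,\qquad I_n\boldsymbol\varphi'\approx U^{\top}I_{n'}\boldsymbol\varphi'.
\end{equation}
For disjoint $S$ and $S_1$, apply the first relation to the two sets in either order. We get $U_SU_{S_1}\approx U_{S_1}U_S$, and these two matrices are independent. Any two limit laws of $U_S$ can be realized along disjoint sets. Hence all matrices in the supports of the limit laws commute. After a unitary change of basis we may take $U$ diagonal.

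Let $\varphi$ be an entry of $\boldsymbol\varphi$. View $L^2(\mu)$ as the tensor product of $L^2(\mu^S)$ and one factor for each $p\in S$. The purity of $S_1\subset S$ is $\E|\langle I_n\varphi,I_{n'}\varphi\rangle|^2$, with $n,n'$ independent $S_1$-parts. By \eqref{eq:U} it tends to $1$, uniformly in $S_1$. Complementary sets of factors have equal purity. By the product test, $\varphi(ny)$ is close in $L^2$ to a product $\prod_{p\in S}\theta_p(v_p(n))\,\tilde\varphi(y)$ of unit vectors.

Since $\|I_n\varphi\|\approx1$, we may replace each $\theta_p$ by a unimodular function with the same argument. Also $n$ is squarefree with probability tending to $1$. So for each $\varepsilon>0$ there is $Q$ such that the sets
\[
\{\psi\in\widehat G:\|\varphi-P_{\psi,S}\varphi\|_2\le\varepsilon\},\qquad\min S>Q,
\]
are nonempty. They are compact and decrease as $S$ grows, so they have a common point $\psi$. Thus $\varphi$ is within $\varepsilon$ of $\cS_\psi$. As these spaces are equal or orthogonal, $\varphi$ lies in one of them, say $\cS_\psi$. The corresponding entry of $U$ is then $\approx\psi(n)\overline{\psi(n')}$, and \eqref{eq:U} gives $\varphi'\in\cS_\psi$ too.
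\end{proof}

The next lemma uses three results from multiplicative number theory. Define a distance on characters by $\mathbb D(\psi,\psi';Y)^2=\sum_{p\le Y}|\psi(p)-\psi'(p)|^2/2p$.
\begin{enumerate}[(i)]
\item \citep[Theorem~1.7]{MR} Let $H\ge H_0(\varepsilon)$, $Y\ge Y_0(\varepsilon,H)$, and $\psi\in\widehat G$. There is $\tau$ with $|\tau|\le Y$ such that, for all but $\varepsilon Y$ integers $n\in[Y,2Y]$,
\[
\Big|\frac1H\sum_{j=1}^H\psi(n+j)-\frac cH\int_n^{n+H}v^{i\tau}\diff v\Big|\le\varepsilon,
\]
where $c=Y^{-1}\sum_{Y<l\le2Y}\psi(l)l^{-i\tau}$.
\item \citep{Hal} If $|c|\ge\delta$, then $\mathbb D(\psi,n^{i\tau'};Y)=O_\delta(1)$ for some $\tau'=\tau+O_\delta(1)$.
\item For each $A$, we have $\mathbb D(1,n^{i\tau};Y)\to\infty$ as $Y\to\infty$, uniformly in $1\le|\tau|\le Y^A$. This follows from the Vinogradov--Korobov estimates \citep{IK}.
\end{enumerate}

\begin{lemma}\label{le:MR}
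For every character $\psi$, the label $\varphi=\E(\psi\mid\cI)$ is zero or an eigenfunction of $T$.
\end{lemma}

\begin{proof}
Put $Y_s=\exp(1/(s-1))$. Suppose that, for some $A$ and all $s$ in a member of the ultrafilter, there is $\tau_s$ with $|\tau_s|\le Y_s^A$ and $\mathbb D(\psi,n^{i\tau_s};Y_s)\le A$. Then fix such numbers $\tau_s$. Otherwise put $\tau_s=0$. Let $\chi(g)=\lim_sg^{i\tau_s}$.

The measure $\zeta_s$ gives mass $1-O(\delta)$ to $[Y_s^\delta,Y_s^{1/\delta}]$. By (ii), (iii), and the triangle inequality, every dyadic block in this range with $|c|\ge\delta$ has $\tau=\tau_s+O_\delta(1)$. The main term in (i) is $c\,n^{i\tau}\int_0^1e^{i\tau Hv/n}\diff v+o(1)$. After division by $n^{i\tau_s}$, it is $O_\delta(1)$-Lipschitz in $\log n$ on each such block, up to $o(1)$. On the other blocks its modulus is at most $\delta$.

Let $g=a/a'\in G$. The points $an$ and $a'n$ lie in the same block, except on a set of mean $O(|\log g|)$. Compare the short averages at these points, and let $H\to\infty$ and $\varepsilon\to0$. We obtain
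\[
\|T_g\varphi-\chi(g)\varphi\|_2^2\le O(\delta)+O_\delta(|\log g|).
\]
Thus $\overline{\chi(g)}\langle T_g\varphi,\varphi\rangle$ extends to a continuous positive definite function on $\mathbb R_{>0}$. So the spectral measure of $\varphi$ is carried by the characters $\chi(n)n^{i\tau}$. By Lemma~\ref{le:class}(c), the projection on $\cS_\psi$ commutes with $\E(\cdot\mid\cI)$, so the spectral measure is also carried by $\psi\cD$. Since $n^{i\tau}\in\cD$ only for $\tau=0$, it is carried by one point.
\end{proof}

\section{Proof of the main result}\label{se:proof}

\subsection{Coordinates}

Fix the partition, and take $V_0$ for the functions $f=1_{E_i}(D\,\cdot)$. For such $f$, let $O_{D,i}$ be $O_f$ with $T_{1/D^2}$ applied to the first variable. Given $d\in\N$ and one of the Fej\'er kernels $h$, write $w_i=w_g$ for $g=1_{E_i}(d\,\cdot)h$. Then $\sum_iw_i=1$.

By Lemma~\ref{le:class}(c), we can choose countably many bounded labels $\varphi_j\in\cS_{\psi_j}$ such that each $O_{D,i}$, conditioned on $\cS$ in its first variable, depends on that variable only through
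\[
\alpha=(T_g\varphi_j)_{g\in G,\,j\in\N}.
\]
The map $\alpha$ takes values in a product $A$ of discs, on which $G$ acts by shifts. We give $A$ the law of $\alpha$.

Choose a countable group $\Psi\subset\widehat G$ that contains the $\psi_j$, the eigenvalues of $G$ on $L^2(A)$, a family of $u$-measurable characters spanning $L^2(u)$, and the characters supplied by Theorem~\ref{th:kernel} for all the $w_i$. Let $K$ be its compact dual, written additively. The natural map $k:G\to K$ has dense image. Put $\xi=(k,b)$. Let $t$ be a countable family of bounded $\cT$-measurable functions, large enough that $\alpha=\alpha(\xi,t)$ and, for all $d$ and $h$,
\begin{equation}\label{eq:Phi}
w_i(x,y)=\Phi_i\big(k(x)+k(y);\,b(x),t(x);\,b(y),t(y)\big)
\end{equation}
for Borel functions $\Phi_i$. The variables $\xi$ and $t$ are independent. Allowing infinite valuations, both take values in compact metric spaces.

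Let $N\subset K$ be the annihilator of the $u$-measurable members of $\Psi$. An element $\nu\in N$ acts on $\xi$ by translating $k$, and on $A$ by multiplying the coordinate $(g,j)$ by $\nu(\psi_j)$. The latter action commutes with $G$, and $\alpha(\nu\xi,t)=\nu\alpha(\xi,t)$. By Lemma~\ref{le:class}(a), a character is either $u$-measurable or orthogonal to $L^2(u)$. Hence $N$ preserves the law of $\xi$, and the $N$-invariant functions of $\xi$ are exactly the functions of $u$.

Let $\pi$ be the law of $(\alpha(x),\xi(y),t(y))$ under $\mu\otimes\mu$. Let $\bar O_{D,i}\in L^\infty(\pi)$ be the conditional expectation of $O_{D,i}$ given this triple.

\subsection{Threads}

For $x\in\N$, let $\Lambda_{x,u}$ be the conditional law of $(\xi(y),t(y),x^2\alpha(y))$ given $u(y)=u$. For bounded functions $U$ of $(\xi,t)$ and $\varphi$ on $A$,
\begin{equation}\label{eq:Lambda}
\Lambda_{x,u}(U\otimes\varphi)=\int T_{x^2}\varphi\cdot U_u\diff\mu,
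\end{equation}
where the label $U_u$ is $\E(U\mid\cI,u)$ evaluated at $u$.

Call $\varphi$ \emph{homogeneous} if it lies in some $\cS_\psi$ with $\psi\in\Psi$. Monomials in the coordinates of $A$ and their conjugates are homogeneous. For homogeneous $\varphi$ and a fixed label $\varphi'$, the sequence $x\mapsto\int T_{x^2}\varphi\cdot\varphi'$ is a.e.\ a function of $\xi(x)$, by Lemma~\ref{le:class}(a) and (c). Approximate $U_u$ by finite sums of labels times functions of $u$. This gives a kernel $\Lambda_{\xi,u}$ such that, under $\zeta_s\otimes\text{Haar}$, the law of $(\xi(x),u,\Lambda_{x,u})$ converges to that of $(\xi,u,\Lambda_{\xi,u})$. The measures $\Lambda_{\xi,u}$ are $N$-invariant, and their last marginal is the law of $\alpha$.

Let $\gamma=(\xi,\eta)$ consist of two independent copies of $\xi$, and put $u=u(\eta)$. A \emph{thread} is a pair $(t,\ell)$ drawn from $\Lambda_{\xi,u}$ conditioned on its first coordinate being $\eta$. To a thread we attach $\lambda=\alpha(\xi,t)$. The variable $t$ is independent of $\gamma$. Let $\nu$ be Haar distributed on $N$ and independent of everything else. Our description of the $N$-invariant functions shows that, given $\gamma$,
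\begin{equation}\label{eq:haar}
(\nu\eta,t,\nu\ell)\text{ has law }\Lambda_{\xi,u},\quad\text{and $\nu\ell$, $\nu\lambda$ each have the law of }\alpha.
\end{equation}

\begin{lemma}\label{le:chain}
There are constants $C_n$ with the following property. For any $M_n\in\N$ there are finite sets $F_n\subset M_n\N$ and random $d_n\in F_n$, independent of the threads given $\gamma$, such that:
\begin{enumerate}[{\rm(a)}]
\item the law of $d_n$ given $\gamma$ depends only on $k(\xi)+k(\eta)$, and gives each point mass at most $C_n/|F_n|$;
\item the law of $(d_n\lambda,d_n^2\ell)$ given $(\gamma,d_n)$ converges in probability to a mixture of measures of the form $\vartheta\otimes\vartheta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d_n$ be uniform among the $d\in F_n$ for which $k(d)+k(\xi)+k(\eta)$ is within $1/n$ of $0$. F{\o}lner sets of $G$ equidistribute in $K$. So there is $C_n$ such that (a) holds for all sufficiently invariant $F_n$. A dilation places $F_n$ in $M_n\N$.

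Let $P$ be the projection of $L^2(A)$ on the closed span of the eigenfunctions. It is both a conditional expectation and a spectral projection, so it preserves boundedness and homogeneity. For homogeneous $\varphi$ the function $|\varphi|$ is $N$-invariant. By \eqref{eq:haar}, $\varphi(d_n\lambda)$ and $\varphi(d_n^2\ell)$ therefore have norm $\|\varphi\|_2$.

An eigenfunction with eigenvalue $\chi$ has the form $\varphi=\chi\beta(t)$. Hence
\[
\varphi(d_n\lambda)=\chi(d_n)\chi(\xi)\beta(t),\qquad
\varphi(d_n^2\ell)=\chi(d_n)^2\chi(\xi)^2\chi(\eta)\beta(t),
\]
and both tend to $\overline{\chi(\eta)}\beta(t)$. So for every monomial $\varphi$, the variables $P\varphi(d_n\lambda)$ and $P\varphi(d_n^2\ell)$ have a common $L^2$ limit $\varphi^*$.

Next let $\varphi\in\cS_\psi$ and $\varphi'\in\cS_{\psi'}$ be bounded functions on $A$, with $P\varphi=0$ or $P\varphi'=0$. Let $g_Q\in G$ have the valuations $b(\xi)-b(\eta)$ at the primes up to $Q$, and zero elsewhere. Since $\bar\psi T_d\varphi$ is a function of $(b,t)$, we can compare $\varphi(dg_Q\alpha(\eta,t))$ with $\varphi(d\lambda)$. They differ only by a unimodular factor depending on $\gamma$ and by a resampling of the valuations above $Q$. The effect of the resampling tends to $0$ in $L^2$ as $Q\to\infty$.

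Put $U=\overline{\psi\psi'}$. For fixed $g$, the function $U(\eta)\varphi(dg\alpha(\eta,t))\varphi'(d^2\ell)$ is $N$-invariant. Its expectation given $\gamma$ is thus its $\Lambda_{\xi,u}$-integral. By \eqref{eq:Lambda}, for finite $F\subset G$,
\[
\E_{d\in F}\big|\E(\varphi(d\lambda)\varphi'(d^2\ell)\mid\gamma)\big|\le\sup_{g,g'\in G}\E_{d\in F}\Big|\int T_{dg}\varphi\cdot T_{d^2g'}\varphi'\cdot U_u\diff\mu\Big|.
\]
Apply Lemma~\ref{le:MR} to the products of $U$ with $u$-measurable characters. It shows that, for a.e.\ $u$, the label $U_u$ lies in the closed span of the eigenfunctions of $T$. If $U_u$ is replaced by a bounded eigenfunction $\varphi''$, the last integral has modulus
\[
\Big|\int T_{g/(dg')}\varphi\cdot\varphi'\varphi''\Big|=\Big|\int\varphi\varphi''\cdot T_{dg'/g}\varphi'\Big|.
\]
By Wiener's lemma the supremum tends to $0$ as $F$ becomes invariant. It does so for a.e.\ $u$, hence also in mean.

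Choose $F_n$ so invariant that these means are $o(1/C_n)$ for the countably many pairs obtained from monomials. Then, for all monomials,
\[
\E(\varphi(d_n\lambda)\varphi'(d_n^2\ell)\mid\gamma,d_n)\to\E(\varphi^*\varphi'^*\mid\gamma)\quad\text{in }L^1.
\]
The map $\varphi\mapsto\varphi^*$ extends to a positive unital linear map on polynomials. It is therefore integration against a random probability measure $\vartheta$ on $A$, which proves (b).
\end{proof}

\subsection{Reading one product in three ways}

The color of a product $dxy$ gives information on $O_{dx,i}$ and on $w_i$. After a factor of $y$ is exchanged with $x$, it also gives information on $w_i$ at a second point.

\begin{lemma}\label{le:witness}
Fix $d$ and $h$. There is a random variable $Z$, whose components include independent variables $\xi,u,t^-,t^+$ with the laws of $\xi,u,t,t$, and there is a measurable color $c(Z;\eta,t,\ell)\in\{1,\dots,r\}$, as follows. Given $Z$, draw $(\eta,t,\ell)$ and $(\eta',t',\ell')$ independently from $\Lambda_{\xi,u}$, and let $c,c'$ be their colors.
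\begin{enumerate}[{\rm(a)}]
\item Conditionally on $k=k(\xi)+k(\eta)$, each of the inequalities
\[
\Phi_c(k;b(\xi),t^-;b(\eta),t)\ge\delta,\qquad\Phi_c(k;b(\eta),t^+;b(\xi),t)\ge\delta
\]
fails with probability at most $r^2\delta$.
\item Let $\mathcal N$ be a Borel set on which $\bar O_{D,i}=0$ a.e.\ for every $D$. Then the event $\{c=c'=i,\ (d^2\ell,\eta',t')\in\mathcal N\}$ is null.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu_s$ have density $\zeta(s)\prod_{p\mid y}(1-p^{1-s})$ with respect to $\mu$. Take $x,\tilde x\sim\zeta_s$ and $y_0\sim\mu_s$ independent. M\"obius inversion gives
\[
\sum_{n\mid y}n^{1-s}\prod_{p\mid y/n}(1-p^{1-s})=1\quad\text{a.e.}
\]
So by \eqref{eq:mean}, $y=\tilde xy_0$ has law $\mu$, and the law of $\tilde x$ given $y$ depends only on $b(y)$. Each fixed prime divides $y_0$ with probability tending to $0$ as $s\to1$.

Weight the joint law by $h(xy)$, which is a function of $x$ and $\omega(y)$. By Lemma~\ref{le:class}(b), this does not change the law of $(x,\tilde x,\xi(y),t(y))$. Let $\Theta$ be the conditional law of
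\[
\big(\xi(y),\ t(y),\ x^2\alpha(y),\ \text{the color of }dxy\big)
\]
given $(x,\tilde x,u(y),\omega(y))$. By the same lemma, its marginal on the first three coordinates is $\Lambda_{x,u(y)}$.

Let $Z$ be the limit in law of $(\xi(x),u(y),t(x),t(\tilde x),\Theta)$. For a periodic sequence $U$, the expectation of $U(y)$ given $\tilde x$ converges uniformly to a function of finitely many valuations of $\tilde x$. Since $t$ is independent of $\xi$, the first four components of $Z$ are independent. The marginal of the limit $\Theta$ is $\Lambda_{\xi,u}$. Let $c(Z;\eta,t,\ell)$ be the first color whose $\Theta$-probability given $(\eta,t,\ell)$ is at least $1/r$.

(a) By the definition of $w_i$, the limit probability that $dxy$ has color $i$, given the arguments in \eqref{eq:Phi}, is $\Phi_i$. So, given $k$, the probability that $c=i$ and $\Phi_i<\delta$ is at most $r\delta$. Summing over $i$ gives the first bound. The pair $(\tilde x,xy_0)$ has the same law and the same product as $(x,y)$, and $t(xy_0)=t(y)$. In the limit, the valuations of $\tilde x$ and $xy_0$ are those of $y$ and $x$, respectively. This gives the second bound.

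(b) Fix $x$, and put $D=dx$ and $f=1_{E_i}(D\,\cdot)$. Let $y,y'$ be conditionally independent with common values of $u$ and $\omega$. Before weighting, the labels of $y$, the labels of $y'$, $u$, and $\omega$ are independent. By \eqref{eq:O}, $f(y)=f(y')=1$ a.s.\ implies $O_f(y,y')>0$. The labels of $y$ are independent of $y'$, so this a.s.\ implies
\[
(D^2\alpha(y),\xi(y'),t(y'))\notin\mathcal N.
\]
Weighting preserves this implication, and the displayed triple still has law $\pi$. Its law on the event $f(y)=f(y')=1$ is thus dominated by $\pi$ restricted to the complement of $\mathcal N$. This domination passes to the limit in $s$.
\end{proof}

\subsection{The Ramsey argument}

\begin{proof}[Proof of Theorem~\ref{th:main}]
\textbf{Step 1: reduction.} Put $\varepsilon_n=1/(nC_n)$. For each $D\le n$ and each $i$, Proposition~\ref{pr:add} gives an integer $M$ for $1_{E_i}(D\,\cdot)$ and $\varepsilon_n$. Let $M_n$ be divisible by all the numbers $D^2M$, and apply Lemma~\ref{le:chain}. For each $d\in F_n$ choose a Fej\'er kernel $h$ for which the proposition holds with $a=d/D^2$, for all these $D$ and $i$. Suppose that, for some $D\le n$, some $i$, and some $d\in F_n$,
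\begin{equation}\label{eq:goal}
\int\bar O_{D,i}(d\alpha(x),\xi(y),t(y))\,w_i(x,y)\,w_i(y,x)>\varepsilon_n.
\end{equation}
By \eqref{eq:Phi} and the choice of $\alpha$, the left side is the main term in Proposition~\ref{pr:add}. Since $h$ is bounded, Proposition~\ref{pr:box} then applies to \eqref{eq:payoff}, and we are done.

Take $\gamma$, $d=d_n$, two threads with first components $t,t'$, and independent Haar elements $\nu,\nu'$ of $N$. Put $x=(\nu\xi,t)$ and $y=(\nu'\eta,t')$. These are independent copies of $(\xi,t)$. Given them, each value of $d$ has probability at most $C_n/|F_n|$. By \eqref{eq:haar}, $(d\alpha(x),y)$ has law $\pi$. Let $\beta_n^i\in L^\infty(\pi)$ be the conditional expectation of $w_i(x,y)w_i(y,x)$ given this variable.

Pass to a subsequence along which $\beta_n^i\to\beta^i$ weakly for every $i$. If $\int\bar O_{D,i}\beta^i\diff\pi>0$ for some $D$ and $i$, then $\int\bar O_{D,i}\beta^i_n\diff\pi>1/n$ for large $n$, and \eqref{eq:goal} follows. So assume, for a contradiction, that
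\begin{equation}\label{eq:contra}
\bar O_{D,i}=0\ \text{ a.e.\ on }\mathcal N_i=\{\beta^i>0\},\quad\text{for all }D\text{ and }i.
\end{equation}

\textbf{Step 2: a homogeneous configuration.} By Ramsey's theorem, choose $R$ so that every $r$-coloring of the pairs of an $R$-set has a monochromatic triangle. Then choose $L$ so that every coloring of the triples of an $L$-set with $r^{\binom R2}$ colors has a homogeneous $4$-set.

Sample $\gamma$, $d=d_n$, conditionally independent threads $(t_j,\ell_j)_{j\le L}$, and independent Haar elements $\nu_1,\dots,\nu_R$ of $N$. Put $\nu_{pq}=\nu_q-\nu_p$. For $j^-<j^+$, sample $Z_{j^-j^+}$ from the law in Lemma~\ref{le:witness}, conditioned on the values $\xi,u(\eta),t_{j^-},t_{j^+}$ of its first four components. For $j^-<j<j^+$ and $p<q$, give the index $(j^-,j,j^+;p,q)$ the color
\[
c(Z_{j^-j^+};\,\nu_{pq}\eta,\,t_j,\,\nu_{pq}\ell_j).
\]

Call the sample \emph{good} if the inequalities of Lemma~\ref{le:witness}(a) hold at every index. The law of $d$ given $(\xi,\nu_{pq}\eta)$ depends only on $k(\xi)+k(\nu_{pq}\eta)$. So by \eqref{eq:haar} and that lemma, the sample is good with probability $1-O_r(\delta)$. We fix $\delta$ in Step~3.

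There are $j_0<j_1<j_2<j_3$, $p<q<q'$, and $i$ such that all indices formed from them have color $i$. Call the first such choice the \emph{type} of the sample. For each type define
\[
Y^1=(\nu_{pq}\,d\lambda_{j_1},\ \nu_{qq'}\eta,\ t_{j_2}),\qquad
Y^2=(\nu_{pq}\,d^2\ell_{j_1},\ \nu_{qq'}\eta,\ t_{j_2}).
\]
Without conditioning on the type, both have law $\pi$, by \eqref{eq:haar}.

Put $x=(\nu_{pq}\xi,t_{j_1})$ and $y=(\nu_{qq'}\eta,t_{j_2})$. Then $Y^1=(d\alpha(x),y)$ and $k(x)+k(y)=k(\xi)+k(\nu_{pq'}\eta)$. On a good sample of this type, the first inequality at $(j_1,j_2,j_3;p,q')$ says that $w_i(x,y)\ge\delta$. The second inequality at $(j_0,j_1,j_2;p,q')$ says that $w_i(y,x)\ge\delta$. Hence the law of $Y^1$ on this event is at most $\delta^{-2}\beta^i_n\pi$.

The indices $(j_0,j_1,j_3;p,q)$ and $(j_0,j_2,j_3;q,q')$ share the variable $Z_{j_0j_3}$, and by \eqref{eq:haar} they use independent draws from $\Lambda_{\xi,u}$. By Lemma~\ref{le:witness}(b) and \eqref{eq:contra}, the law of $Y^2$ on samples of this type is at most $1_{\mathcal N_i^c}\pi$.

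\textbf{Step 3: matching $Y^1$ with $Y^2$.} By the product Ramsey theorem \citep{GRS}, there is $M$ with the following property. Color by types the $L$-tuples of pairs from $\{1,\dots,M\}$. Then there are $3$-sets $S_1,\dots,S_L$ such that all tuples in $\binom{S_1}2\times\dots\times\binom{S_L}2$ have one type. The number $M$ depends only on $r$. Fix $\delta$ so that a sample fails to be good with probability at most $\frac12\binom M2^{-L}$.

Let $\Delta$ be the conditional law of $(t_j,d\lambda_j,d^2\ell_j)$ given $(\gamma,d)$. Along a further subsequence, take a joint limit in law of $\gamma$, the $\nu_p$, $\Delta$, these $L$ triples, the type, and the indicator of goodness. In the limit, the triples are independent with law $\Delta$ given $(\gamma,(\nu_p),\Delta)$. By Lemma~\ref{le:chain}(b), the marginal of $\Delta$ on $A\times A$ is a.s.\ a mixture of measures $\vartheta\otimes\vartheta$. Since $Y^1$ and $Y^2$ are continuous functions of the data, the bounds of Step~2 persist. So a.s., on a good limit sample whose type has color $i$,
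\begin{equation}\label{eq:sep}
Y^1\in\mathcal N_i\quad\text{and}\quad Y^2\notin\mathcal N_i.
\end{equation}

Now sample $(\gamma,(\nu_p),\Delta)$ once. Independently for each $j\le L$, do the following. Draw $\vartheta$ from the mixture, and then independent points $a_{j,1},\dots,a_{j,M}$ with law $\vartheta$. For each pair $v<v'$, complete $(a_{j,v},a_{j,v'})$ to a triple $(t_{j,vv'},a_{j,v},a_{j,v'})$ with law $\Delta$.

An $L$-tuple of pairs selects one triple for each $j$. Draw its type and goodness from their conditional law. Every $L$-tuple now carries a copy of the limit sample. With positive probability all of them are good and satisfy \eqref{eq:sep}.

Fix such an outcome. Take $S_1,\dots,S_L$ with a constant type, and let $j_1$ and $i$ be as in that type. Write $S_{j_1}=\{v<v'<v''\}$. Consider two tuples in $\binom{S_1}2\times\dots\times\binom{S_L}2$ that differ only in place $j_1$, where the first has $\{v,v'\}$ and the second has $\{v',v''\}$. Both $Y^2$ of the first and $Y^1$ of the second have first coordinate $\nu_{pq}a_{j_1,v'}$, and their other coordinates agree. This contradicts \eqref{eq:sep}.
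\end{proof}

\section{Examples}\label{se:ex}

\begin{example}[Odd numbers]
If $BC$ consists of odd numbers, then $B+C$ consists of even numbers. So a set of positive density need not contain the configuration, and Theorem~\ref{th:main} cannot be proved by selecting an arbitrary dense color class.
\end{example}

\begin{example}[Leading digits]
Color $n$ according to the position of $\log n$ in $\mathbb R/\mathbb Z$. Suppose that the logarithms of the elements of $B$ and $C$ converge there to $\theta$ and $\theta'$. Then those of $B+C$ accumulate at both $\theta$ and $\theta'$, depending on which summand is much larger, while those of $BC$ accumulate at $\theta+\theta'$. The two orders of integration thus give different sums, and a Schur triple is needed. This is the role of the triangle $p<q<q'$ in the proof.
\end{example}

\section{Conclusions}\label{se:concl}

Every finite coloring of $\N$, and hence of any ring of characteristic zero, has a color class containing both the sumset and the product set of two infinite sets. By \citet{H84}, one cannot require $B=C$, even after discarding the diagonal terms.

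\citet{CS} obtain equilibria that are valid for every order of integration when the payoff depends on a single group operation. Our payoff involves two operations, and the two orders may give different outcomes. It is enough that both succeed on a common event of positive probability.

Quadratic phases and multiplicative characters are also the structured objects of \citet{GS} in finite fields, and our use of a logarithmic type of mean is close in spirit to \citet{Ric}. Those works concern finite patterns, where the two orders need not be compared. Here that comparison is carried out by Theorem~\ref{th:kernel} and Lemmas~\ref{le:chain} and~\ref{le:witness}.

Our proof does not place $B$ or $C$ inside the color class. We do not know whether this is always possible.

\begin{thebibliography}{99}\small

\bibitem[Alweiss(2023)]{Alw} R.~Alweiss. Monochromatic sums and products over $\Q$. arXiv:2307.08901, 2023.

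\bibitem[Bowen and Sabok(2024)]{BS} M.~Bowen and M.~Sabok. Monochromatic products and sums in the rationals. \emph{Forum Math. Pi} 12, e17, 2024.

\bibitem[Capraro and Scarsini(2012)]{CS} V.~Capraro and M.~Scarsini. Existence of equilibria in countable games: an algebraic approach. arXiv preprint, 2012.

\bibitem[Di~Nasso et~al.(2015)]{DN} M.~Di~Nasso, I.~Goldbring, R.~Jin, S.~Leth, M.~Lupini, and K.~Mahlburg. On a sumset conjecture of Erd\H{o}s. \emph{Canad. J. Math.} 67, 2015.

\bibitem[Frantzikinakis and Host(2018)]{FH} N.~Frantzikinakis and B.~Host. Weighted multiple ergodic averages and correlation sequences. \emph{Ergodic Theory Dynam. Systems} 38, 2018.

\bibitem[Graham et~al.(1990)]{GRS} R.~Graham, B.~Rothschild, and J.~Spencer. \emph{Ramsey Theory}, 2nd ed. Wiley, 1990.

\bibitem[Green and Sanders(2016)]{GS} B.~Green and T.~Sanders. Monochromatic sums and products. \emph{Discrete Anal.} 2016:5.

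\bibitem[Griffin(2026)]{Gri} C.~Griffin. Infinite sum-product configurations in parallel. arXiv:2605.24751, 2026.

\bibitem[Hal\'asz(1968)]{Hal} G.~Hal\'asz. \"Uber die Mittelwerte multiplikativer zahlentheoretischer Funktionen. \emph{Acta Math. Acad. Sci. Hungar.} 19, 1968.

\bibitem[Harrow and Montanaro(2013)]{HM} A.~Harrow and A.~Montanaro. Testing product states, quantum Merlin--Arthur games and tensor optimization. \emph{J. ACM} 60, 2013.

\bibitem[Hindman(1974)]{H74} N.~Hindman. Finite sums from sequences within cells of a partition of $\N$. \emph{J. Combin. Theory Ser. A} 17, 1974.

\bibitem[Hindman(1984)]{H84} N.~Hindman. Partitions and pairwise sums and products. \emph{J. Combin. Theory Ser. A} 37, 1984.

\bibitem[Hindman et~al.(2023)]{HIL} N.~Hindman, M.-R.~Ivan, and I.~Leader. Some new results on monochromatic sums and products in the rationals. \emph{New York J. Math.} 29, 2023.

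\bibitem[Iwaniec and Kowalski(2004)]{IK} H.~Iwaniec and E.~Kowalski. \emph{Analytic Number Theory}. Amer. Math. Soc., 2004.

\bibitem[K\'atai(1986)]{Kat} I.~K\'atai. A remark on a theorem of H.~Daboussi. \emph{Acta Math. Hungar.} 47, 1986.

\bibitem[Kra et~al.(2024)]{KMRR24} B.~Kra, J.~Moreira, F.~K.~Richter, and D.~Robertson. Infinite sumsets in sets with positive density. \emph{J. Amer. Math. Soc.} 37, 2024.

\bibitem[Kra et~al.(2025)]{KMRR25} B.~Kra, J.~Moreira, F.~K.~Richter, and D.~Robertson. Problems on infinite sumset configurations in the integers and beyond. \emph{Bull. Amer. Math. Soc.} 62, 2025. Numbering as in arXiv:2311.06197.

\bibitem[Li and Su(2026)]{LS} S.~Li and Y.~Su. Solutions to several problems on infinite sumset configurations. arXiv:2610.39637, 2026.

\bibitem[Matom\"aki and Radziwi{\l}{\l}(2020)]{MR} K.~Matom\"aki and M.~Radziwi{\l}{\l}. Multiplicative functions in short intervals II. arXiv:2007.04290, 2020.

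\bibitem[Moreira(2017)]{Mor} J.~Moreira. Monochromatic sums and products in $\N$. \emph{Ann. of Math.} 185, 2017.

\bibitem[Moreira et~al.(2019)]{MRR} J.~Moreira, F.~K.~Richter, and D.~Robertson. A proof of a sumset conjecture of Erd\H{o}s. \emph{Ann. of Math.} 189, 2019.

\bibitem[OpenAI(2026)]{OAI} OpenAI. Monochromatic finite sums and products in the positive integers. Preprint, github.com/openai/math, 2026.

\bibitem[Richter(2025)]{Ric} F.~K.~Richter. Sums and products in sets of positive density. arXiv:2507.00515, 2025.

\end{thebibliography}

\end{document}
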